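\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,float}
\usepackage{algorithm,algorithmic}
\usepackage[a4paper]{geometry}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cJ}{\mathcal{J}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}

\title{Hilbert's 17th problem with Lipschitz gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the regularity of the rational functions in Hilbert's 17th problem. Every nonnegative real polynomial is a sum of squares of rational functions by Artin's theorem, and it is known that these functions can be chosen continuous. We prove that, in any number of variables, they can be chosen \emph{continuously differentiable on the whole space, with locally Lipschitz gradients}. This is the regularity that the Fefferman--Phong theorem provides without the requirement of rationality, and it cannot be raised to $C^2$ in four or more variables. The proof rests on a refinement of Artin's theorem that bounds the derivatives of all orders. In particular, every nonnegative polynomial $f$ is also a sum of squares of rational functions that obey the same Cauchy estimates as $\sqrt f$.
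\end{abstract}

\section{Introduction}

Hilbert's 17th problem asks whether a polynomial $f\in\bR[x_1,\dots,x_n]$ that is nonnegative on $\bR^n$ admits a representation
\begin{equation}\label{sos}
f=g_1^2+\cdots+g_s^2,\qquad g_1,\dots,g_s\in\bR(x_1,\dots,x_n).
\end{equation}
Artin \cite{Artin} answered it affirmatively. Identities of this kind are basic in real algebraic geometry \cite{BCR} and serve as certificates in polynomial optimization \cite{Lasserre,Parrilo}. Since denominators cannot be dispensed with \cite{Hilbert}, the $g_l$ may be singular at some real points, and one would like to know how mild these singularities can be made.

In some cases they can be avoided altogether. A power of $1+\|x\|^2$ is a common denominator when the homogenization of $f$ is positive definite \cite{Reznick}, and for every nonnegative $f$ when $n\le2$ \cite{Scheiderer}. For $n\geq3$, however, there are polynomials with \emph{bad points}, at which every common denominator vanishes (see \cite{Benoist,Delzell}). For general $f$, Stengle's Positivstellensatz \cite{Stengle} implies that the $g_l$ can be chosen to extend \emph{continuously} to $\bR^n$, an observation attributed to Kreisel. Rational functions with a $C^k$ extension, called $k$-regulous functions, have since been studied systematically \cite{FHMM,KN,Kucharz}. Their sums of squares were considered in \cite{FHMM} and, with emphasis on the plane, in \cite{FMQ}.

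More is known if rationality is given up. Fefferman and Phong \cite{FP} showed that a nonnegative function with bounded fourth derivatives is a sum of squares of functions with Lipschitz gradients (see also \cite{Guan}). In one variable $C^2$ summands are possible for $C^4$ functions \cite{Bony}, whereas in four or more variables they are not \cite{BBCP}. The Fefferman--Phong construction uses compactly supported partitions of unity, square roots and implicit functions, so it does not produce a representation of the form \eqref{sos}. Conversely, the algebraic proofs of \eqref{sos} give the bound $|g_l|\le\sqrt f$ but no bound on derivatives.

Our aim is to obtain both conclusions at once. The argument has two ingredients.
First, Artin's theorem can be refined so as to control derivatives, by comparing lowest-order Taylor terms over arbitrary real closed fields and applying the abstract Positivstellensatz of Krivine and Stengle \cite{Krivine,Stengle}. Second, the exact minimization in one variable that drives the induction of Fefferman and Phong can be replaced by a Newton step and a quartic penalty, which are rational. The results are as follows.
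\begin{itemize}
\item Every nonnegative polynomial has a representation \eqref{sos} in which each $g_l$ extends to a $C^1$ function on $\bR^n$ with locally Lipschitz gradient (Theorem \ref{main}). No condition is imposed on $n$, on the degree or on the zero set.
\item For every $n\ge4$, this cannot be improved to twice differentiable summands (Subsection \ref{sharp}).
\item There is also a representation \eqref{sos} whose summands satisfy, to all orders, the derivative bounds that Cauchy's inequalities give for $\sqrt f$ (Theorem \ref{cauchy}).
\end{itemize}
As far as we know, it was previously open for $n\geq 3$ whether the $g_l$ can always be chosen of class $C^1$, or even locally Lipschitz.

The paper proceeds as follows. Subsection \ref{notation} fixes the notation. Sections \ref{sec:bounds} and \ref{sec:lip} state the results on derivative bounds and on Lipschitz gradients. Section \ref{sec:ex} gives two examples, Section \ref{sec:proof} contains the proofs, and Section \ref{sec:conclude} lists some remaining questions. The three classical algebraic theorems that we use are stated in Appendix \ref{app}.

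\subsection{Notation and terminology}\label{notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix, $e_j$ for the $j$th coordinate vector, and $[n]=\{1,\dots,n\}$. The letters $\alpha,\beta$ denote multi-indices. The class $C^{k,1}$ consists of the $C^k$ functions whose derivatives of order $k$ are Lipschitz continuous. The \emph{order} of a nonzero formal power series is the least degree of a monomial occurring in it, and its \emph{initial form} is its homogeneous part of that degree.

A property holds \emph{generically} if it holds on a nonempty Zariski open subset of $\bR^n$. Our functions need only be defined generically, and we identify two functions that agree generically. They form a commutative ring containing the field of rational functions. A \emph{weight} is a generically positive function. We write $u\lesssim v$ if $u\le Cv$ generically for some constant $C>0$, and $u=O(v)$ if $|u|\lesssim v$.

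The next definition is a pointwise form of H\"ormander's symbol classes \cite{Hormander}.

\begin{defi}\label{def:S}
Let $\mu$ and $\sigma$ be weights. A function $h$ belongs to $S(\mu,\sigma)$ if there are a nonempty Zariski open set $U$ and constants $C_\alpha$ such that $h$ is $C^\infty$ on $U$ and
\[
|\partial^\alpha h(x)|\le C_\alpha\,\mu(x)\,\sigma(x)^{-|\alpha|}\qquad\text{for all } x\in U\text{ and all }\alpha .
\]
A generically nonzero function $h$ is called $\sigma$-moderate if $h\in S(|h|,\sigma)$.
\end{defi}

\begin{defi}\label{def:scale}
A weight $\sigma$ is called a scale if it is $\sigma$-moderate and $\sigma^m$ is a rational function for some even integer $m\geq2$.
\end{defi}

\section{Sums of squares with derivative bounds}\label{sec:bounds}

This section deals with a rational function $r$ whose relative variation is controlled on a prescribed scale, in the following sense.

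\begin{assumption}\label{a1}
\begin{enumerate}[label=(\roman*)]
\item $\sigma$ is a scale.
\item $r$ is a generically positive rational function, and it is $\sigma$-moderate.
\end{enumerate}
\end{assumption}

Under this assumption $\sqrt r$ belongs to $S(\sqrt r,\sigma)$, but it is usually not rational. Artin's theorem provides rational summands, but they may oscillate on distances much smaller than $\sigma$. Our first theorem combines the two properties. It is proved in Subsection \ref{sec:proof1}.

\begin{thm}[{\bf Artin's theorem with derivative bounds}]\label{tame}
Under Assumption \ref{a1}, there are finitely many rational functions $g_l\in S(\sqrt r,\sigma)$ such that $r=\sum_l g_l^2$.
\end{thm}

For a nonconstant polynomial $f$, the natural length is the distance to its complex zeros,
\[
\Delta(x)=\min\{\|z-x\| : z\in\bC^n,\ f(z)=0\}.
\]
Theorem \ref{tame} then takes the following form, which is also proved in Subsection \ref{sec:proof1}.

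\begin{thm}[{\bf Cauchy estimates for the summands}]\label{cauchy}
Let $f$ be a nonconstant polynomial that is nonnegative on $\bR^n$. Then $f$ has a representation \eqref{sos} in which every $g_l$ extends to a $C^\infty$ function on $\{f>0\}$ and satisfies there
\[
|\partial^\alpha g_l|\le C_\alpha\sqrt f\,\Delta^{-|\alpha|}\qquad\text{for all }\alpha .
\]
\end{thm}

\begin{rem}
For $|\alpha|=2$ this bound can blow up at the zeros of $f$. It does so already for $f=x_1^2+x_2^2$, where $\Delta=\|x\|/\sqrt2$. Near a zero with nonzero Hessian, a summand with Lipschitz gradient has to be more regular than $\sqrt f$. The next section constructs such summands.
\end{rem}

\section{Sums of squares with Lipschitz gradients}\label{sec:lip}

Our construction passes through functions that are not polynomials. We therefore work in a larger class, which is preserved at each step.

\begin{defi}\label{def:adm}
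A rational function $f$ is called admissible if it is generically nonnegative and $f\in S(\sigma^4,\sigma)$ for some weight $\sigma$. For $I\subseteq[n]$, it is called $I$-flat if
\[
|\partial_i f|\lesssim f^{3/4}\qquad\text{for all } i\in I .
\]
\end{defi}

With an admissible $f\neq0$ we associate
\begin{equation}\label{rho}
R=f+\|\nabla^2f\|^2,\qquad \rho=R^{1/4}.
\end{equation}
Lemma \ref{basic} will show that $\rho$ is a scale and that $f\in S(\rho^4,\rho)$.

Let us recall the idea of \cite{FP}. Where $f$ is comparable to $\rho^4$, one takes its square root. Elsewhere some $\partial_j^2f$ is comparable to $\rho^2$, and one writes locally
\[
f(x)=\Big(f(x)-\min_t f(x+te_j)\Big)+\min_t f(x+te_j).
\]
The first term is a square. The second does not depend on $x_j$, which permits an induction on the number of variables.

We replace the minimizer by the Newton step, and the minimal value by a penalized Taylor polynomial. With $a=\partial_jf$, $b=\partial_j^2f$, $c=\partial_j^3f$ and a \emph{penalty parameter} $K>0$, let
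\begin{equation}\label{tauF}
\tau_j=-\frac ab,\qquad F_j=f+a\tau_j+\frac b2\tau_j^2+\frac c6\tau_j^3+K\tau_j^4,\qquad V_j=\frac b2-\frac c6\tau_j-K\tau_j^2 .
\end{equation}
These functions are rational, and $a\tau_j=-b\tau_j^2$ gives
\begin{equation}\label{split}
f=F_j+\tau_j^2V_j .
\end{equation}
The function $F_j$ still depends on $x_j$, but a suitable multiple of it is flat in that direction. Our induction therefore runs over the number of flat directions.

Two defects remain: $V_j$ can be negative, and $\tau_j$ has poles. The first is repaired by a second penalty term, and the second by a rational partition of unity that vanishes to high order at the poles. Both use a nonnegative rational function $\gamma$ that is comparable to $\rho^2$ wherever $f/R$ is small. It is constructed in Lemma \ref{gamma}. The complete step reads as follows.

\begin{algorithm}[H]
\caption{A rational reduction step}\label{alg}
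\begin{algorithmic}[1]
\REQUIRE $I\subsetneq[n]$, an admissible $I$-flat function $f\ne0$, constants $K,\Lambda>0$, and an even integer $M\geq4$.
\STATE With $\gamma$ from Lemma \ref{gamma}, put $\delta_0=f/R$ and $\delta_j=\gamma\,\partial_j^2f/R$ for $j\in[n]\setminus I$. Let $\cJ$ be the set of $j\in[n]\setminus I$ for which $\delta_j$ is not identically zero.
\STATE Put $\Theta=\delta_0^M+\sum_{j\in\cJ}\delta_j^M$ and $f_0=\delta_0^Mf/\Theta$.
\STATE For $j\in\cJ$, define $\tau_j,F_j,V_j$ by \eqref{tauF} and put
\[
D_j=\frac{\Lambda}{\gamma\delta_j^6},\qquad W_j=V_j+D_jf,\qquad E_j=1+D_j\tau_j^2,\qquad \omega_j=\frac{\delta_j^M}{\Theta E_j}.
\]
\STATE \textbf{Output}: $f_0$, and $\omega_jF_j$ and $\tau_j^2\omega_jW_j$ for $j\in\cJ$.
\end{algorithmic}
\end{algorithm}

By \eqref{split} we have $E_jf=F_j+\tau_j^2W_j$. Hence the outputs add up to $f$:
\begin{equation}\label{decomp}
f=f_0+\sum_{j\in\cJ}\omega_jF_j+\sum_{j\in\cJ}\tau_j^2\omega_jW_j .
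\end{equation}
The next theorem describes the three kinds of terms. Its proof is given in Subsection \ref{sec:proof2}.

\begin{thm}[{\bf Properties of Algorithm \ref{alg}}]\label{step}
Let $I\subsetneq[n]$ and let $f\neq0$ be admissible and $I$-flat. Then $K$, $\Lambda$ and $M$ can be chosen so that the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item $f_0$ is admissible and $[n]$-flat.
\item For $j\in\cJ$, the function $\omega_jF_j$ is admissible and $(I\cup\{j\})$-flat.
\item For $j\in\cJ$, the function $\tau_j^2\omega_jW_j$ is a finite sum of squares of rational functions whose second derivatives are generically bounded.
\end{enumerate}
\end{thm}

Repeating this step leads to our main result, which is also proved in Subsection \ref{sec:proof2}.

\begin{thm}[{\bf Hilbert's 17th problem with Lipschitz gradients}]\label{main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
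\item Every admissible function is a finite sum of squares of rational functions that extend to $C^{1,1}$ functions on $\bR^n$.
\item Every polynomial that is nonnegative on $\bR^n$ has a representation \eqref{sos} in which each $g_l$ extends to a $C^1$ function on $\bR^n$ with locally Lipschitz gradient.
\end{enumerate}
\end{thm}

\begin{rem}
(i) In particular, every nonnegative polynomial is a sum of squares of $1$-regulous functions. (ii) If $f$ has coefficients in $\mathbb Q$, the $g_l$ can be taken in $\mathbb Q(x_1,\dots,x_n)$. Indeed, Artin's theorem holds over $\mathbb Q$ and $K,\Lambda$ can be taken to be integers, so the proofs apply with this field in place of $\bR(x_1,\dots,x_n)$.
\end{rem}

\section{Examples}\label{sec:ex}

The first example shows that Theorem \ref{main} is sharp. The second explains why $\rho$ cannot simply be replaced by a rational function.

\subsection{A polynomial without twice differentiable summands}\label{sharp}

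The following argument is classical (cf.\ \cite{BBCP}). Let $n\ge4$ and consider the Choi--Lam form \cite{CL}
\[
f=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2+x_4^4-4x_1x_2x_3x_4,
\]
which is nonnegative by the arithmetic--geometric mean inequality. Suppose that $f=\sum_lg_l^2$ near the origin, with finitely many $g_l$, each twice differentiable at the origin. Since $|g_l|\le\sqrt f$, Taylor's formula gives $g_l=q_l+o(\|x\|^2)$ for quadratic forms $q_l$. Hence $f=\sum_lq_l^2$, and we may set $x_5=\dots=x_n=0$.

For $i\le3$, the monomial $x_i^4$ is absent from $f$, so no $q_l$ contains $x_i^2$. The monomial $x_i^2x_4^2$ is absent too, so no $q_l$ contains $x_ix_4$. Then $\sum_lq_l^2$ does not contain $x_1x_2x_3x_4$, a contradiction. Thus, for each $n\geq4$, every nonnegative polynomial on $\bR^n$ is a sum of squares of $k$-regulous functions if and only if $k\le1$.

\subsection{A polynomial with a fractional scale}

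Let $f=x_2^4+x_1^3x_2^2+x_1^6$, which is at least $(x_2^4+x_1^6)/2$. On the axis $x_2=0$, near the origin, $\rho^2$ is comparable to $|x_1|^3$. No nonnegative rational function of $x_1$ has this size. This is why Definition \ref{def:scale} requires only a power of $\sigma$ to be rational, and why $\gamma$ is asked to match $\rho^2$ only where $f/R$ is small.

\section{Proof of the main results}\label{sec:proof}

We treat Theorems \ref{tame} and \ref{cauchy} first, and then Theorems \ref{step} and \ref{main}.

\subsection{Proof of the main results in Section \ref{sec:bounds}}\label{sec:proof1}

We begin with two lemmas. The first collects elementary rules. Parts (i) and (ii) will be used without further mention.

\begin{lemma}\label{rules}
\begin{enumerate}[label=(\roman*)]
\item $S(\mu,\sigma)$ is a vector space, and
\[
S(\mu,\sigma)\,S(\mu',\sigma)\subseteq S(\mu\mu',\sigma),\qquad \partial^\alpha S(\mu,\sigma)\subseteq S(\mu\sigma^{-|\alpha|},\sigma).
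\]
If $\mu\lesssim\mu'$ and $\sigma'\lesssim\sigma$, then $S(\mu,\sigma)\subseteq S(\mu',\sigma')$.
\item If $h$ is $\sigma$-moderate, so are $1/h$ and $|h|^\theta$ for every $\theta\in\bR$.
\item Let $\Omega\subseteq\bR^n$ be open and convex. If the derivatives of order $k+1$ of a rational function $g$ are generically bounded on $\Omega$, then $g$ extends to a $C^{k,1}$ function on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definition and the Leibniz rule. For (ii), note that $\partial^\alpha|h|^\theta$ is a linear combination of products $|h|^\theta\prod_k(\partial^{\alpha_k}h/h)$ with $\sum_k\alpha_k=\alpha$, and that $1/h=h|h|^{-2}$.

For (iii), let $U$ be a nonempty Zariski open set on which a denominator of $g$ does not vanish and such that the bounds hold on $U\cap\Omega$. Let $x,y\in U\cap\Omega$, and let $h=\partial^\beta g$ with $|\beta|=k$. The segment $[x,y]$ has only finitely many points outside $U$. The rational function $t\mapsto h(x+t(y-x))$ has derivative at most $C\|y-x\|$ in absolute value at all other $t\in[0,1]$. It therefore has no pole in $[0,1]$, and $|h(y)-h(x)|\le C\|y-x\|$.

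So the derivatives of order $k$ are Lipschitz on $U\cap\Omega$, and in particular bounded on its bounded subsets. Repeating the argument, all derivatives of lower order are Lipschitz on bounded subsets of $U\cap\Omega$. Since $U$ is dense, all of them extend continuously to $\Omega$. For $h=\partial^\beta g$ with $|\beta|<k$, the identity
\[
h(y)-h(x)=\int_0^1\langle\nabla h(x+t(y-x)),y-x\rangle\,dt
\]
holds for $x,y\in U\cap\Omega$. By continuity it holds for the extensions at all $x,y\in\Omega$, which proves (iii).
\end{proof}

The second lemma rescales an identity of Artin around each point. The normalization by $\nu$ is modelled on H\"ormander's weighted norms of polynomials \cite{Hormander}.

\begin{lemma}\label{jets}
Let $\sigma$ be a scale, with $m$ as in Definition \ref{def:scale}, and let $\mu$ be a $\sigma$-moderate weight. Let $r\in S(\mu,\sigma)$ be a generically nonnegative rational function. Using Theorem \ref{artin}, choose polynomials $q\ne0$ and $p_i$ with
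\begin{equation}\label{pq}
\sum_ip_i^2=rq^2 .
\end{equation}
Define
\[
\nu=\Big(\sum_\alpha\Big(\frac{\sigma^{|\alpha|}\partial^\alpha q}{\alpha!}\Big)^m\Big)^{1/m},\quad
Q_\alpha=\frac{\sigma^{|\alpha|}\partial^\alpha q}{\alpha!\,\nu},\quad
P_{i,\alpha}=\frac{\sigma^{|\alpha|}\partial^\alpha p_i}{\alpha!\,\nu\sqrt\mu},\quad
J_\alpha=\frac{\sigma^{|\alpha|}\partial^\alpha r}{\alpha!\,\mu}.
\]
Then $\nu^m$ is rational, all $Q_\alpha,P_{i,\alpha},J_\alpha$ lie in $S(1,\sigma)$, and
\begin{equation}\label{key}
\sum_\alpha Q_\alpha^m=1,\qquad \sum_iP_i(v)^2=J(v)Q(v)^2 .
\end{equation}
Here $Q(v)=\sum_\alpha Q_\alpha v^\alpha$ and $P_i(v)=\sum_\alpha P_{i,\alpha}v^\alpha$ are polynomials in $v=(v_1,\dots,v_n)$, and $J(v)=\sum_\alpha J_\alpha v^\alpha$ is a formal power series.
\end{lemma}

\begin{proof}
The rationality of $\nu^m$ and the first identity in \eqref{key} are immediate. The second identity is the Leibniz rule applied to \eqref{pq}.

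The definition of $\nu$ gives $q\in S(\nu,\sigma)$. Hence $\sigma^{|\alpha|}\partial^\alpha q\in S(\nu,\sigma)$ for each $\alpha$, and $\nu^m\in S(\nu^m,\sigma)$. Thus $\nu$ is $\sigma$-moderate and $Q_\alpha\in S(1,\sigma)$. The hypotheses on $r$ and $\mu$ give $J_\alpha\in S(1,\sigma)$.

By \eqref{key}, the finitely many coefficients of $\sum_iP_i(v)^2$ are generically bounded. Therefore $\max_{\|v\|\le1}|P_i(v)|\lesssim1$. All norms on the polynomials of a given degree are equivalent, so $|P_{i,\alpha}|\lesssim1$ for all $\alpha$. This says that $p_i\in S(\nu\sqrt\mu,\sigma)$, and hence $P_{i,\alpha}\in S(1,\sigma)$.
\end{proof}

These two lemmas suffice for Theorem \ref{tame}.

\begin{proof}[\textbf{Proof of Theorem \ref{tame}}]
Let $A$ be the ring of rational functions in $S(1,\sigma)$. Apply Lemma \ref{jets} with $\mu=r$, so that $J_0=1$. Since $\sigma^m$, $\nu^m$ and $r^{m/2}$ are rational,
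\begin{equation}\label{inA}
J_\alpha^m,\quad Q_\alpha Q_\beta^{m-1},\quad P_{i,\alpha}P_{i',\beta}^{m-1}\ \in A\qquad\text{whenever }|\alpha|=|\beta| .
\end{equation}
Let $H$ range over the finitely many nonzero products $P_{i,\alpha}Q_\beta^{m-1}$ with $|\alpha|=|\beta|$. For each of them,
\[
\sqrt r\,H=\frac{\sigma^{m|\alpha|}\,\partial^\alpha p_i\,(\partial^\beta q)^{m-1}}{\alpha!\,(\beta!)^{m-1}\,\nu^m}
\]
is a rational function in $S(\sqrt r,\sigma)$. In particular $HH'\in A$ for any two such products, and
\[
u:=\sum_HH^2\in A .
\]

We claim that $\varphi(u)>0$ for every ring homomorphism $\varphi$ from $A$ to a real closed field $\bK$. Let $B$ be the ring of functions generated over $A$ by all $J_\alpha$, $Q_\alpha$ and $P_{i,\alpha}$. By \eqref{inA}, the $m$th power of each generator lies in $A$, so $B$ is integral over $A$. By Theorem \ref{extend}, $\varphi$ extends to a homomorphism from $B$ to the algebraically closed field $\bK(\sqrt{-1})$. We denote the extension by $\varphi$ again and apply it coefficientwise to \eqref{key}.

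The first identity shows that $\varphi(Q)\ne0$. Let $k$ be its order, and let $\eta$ be one of its nonzero coefficients of degree $k$. If $z$ is another coefficient of degree $k$, then $z/\eta=z\eta^{m-1}/\eta^m\in\bK$ by \eqref{inA}. So the initial form of $\varphi(Q)$ is $\eta\tilde q$, where $\tilde q$ is a nonzero form over $\bK$. As $J_0=1$, the initial form of $\varphi(J)\varphi(Q)^2$ is $\eta^2\tilde q^{\,2}$.

It follows that the $\varphi(P_i)$ are not all zero. Let $l$ be the least of their orders, and let $\zeta$ be a nonzero coefficient of degree $l$ of one of them. By \eqref{inA} again, the part of degree $l$ of each $\varphi(P_i)$ is $\zeta\tilde p_i$, where the $\tilde p_i$ are forms over $\bK$, not all zero. Since $\bK$ is ordered, $\sum_i\tilde p_i^{\,2}\ne0$. Comparing initial forms in \eqref{key}, we obtain
\[
l=k,\qquad \zeta^2\sum_i\tilde p_i^{\,2}=\eta^2\tilde q^{\,2}.
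\]
Evaluate this at a point $v\in\bK^n$ with $\tilde q(v)\neq0$. We find that $(\zeta/\eta)^2$ is a positive element of $\bK$, so $\zeta/\eta\in\bK$. Because $l=k$, one of the products, say $H_0$, satisfies
\[
\varphi(H_0)=\zeta\eta^{m-1}=(\zeta/\eta)\,\eta^m\in\bK\setminus\{0\}.
\]
For every product $H$ we then have $\varphi(H)=\varphi(HH_0)/\varphi(H_0)\in\bK$. Hence $\varphi(u)\ge\varphi(H_0)^2>0$, as claimed.

By Theorem \ref{pss}, there are sums of squares $s,t$ of elements of $A$ with $tu=1+s$. Since $1+s\ge1$ generically, $1+s$ is $\sigma$-moderate and $(1+s)^{-1}\in A$. Consequently
\[
r=\frac{r\,tu}{1+s}=\Big(\sum_H(\sqrt r\,H)^2\Big)\cdot\frac{t\,(1+s)}{(1+s)^2}.
\]
The last factor is a sum of squares of elements of $A$. Expanding the product gives the required representation.
\end{proof}

We next deduce Theorem \ref{cauchy}.

\begin{proof}[\textbf{Proof of Theorem \ref{cauchy}}]
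Let $k=\deg f$ and $m=2\cdot k!$. Define a weight $\sigma$ by
\[
\sigma^{-m}=\sum_{1\le|\alpha|\le k}\big(\partial^\alpha f/f\big)^{m/|\alpha|}.
\]
All the exponents are even, so $|\partial^\alpha f|\le f\sigma^{-|\alpha|}$ for every $\alpha$. Thus $f$ is $\sigma$-moderate and $\partial^\alpha f/f\in S(\sigma^{-|\alpha|},\sigma)$. It follows that $\sigma^{-m}$ is $\sigma$-moderate, so $\sigma$ is a scale. Theorem \ref{tame} yields \eqref{sos} with $g_l\in S(\sqrt f,\sigma)$.

Suppose that $f(x)>0$, and let $v\in\bC^n$ be a unit vector. The polynomial $t\mapsto f(x+tv)$ has no zero with $|t|<\Delta(x)$. Factoring it gives $|f(x+tv)|\le2^kf(x)$ for $|t|\le\Delta(x)$. Cauchy's inequalities now imply $|\partial^\alpha f|\lesssim f\Delta^{-|\alpha|}$, and hence $\Delta\lesssim\sigma$. So the asserted bounds hold generically. Apply Lemma \ref{rules}(iii) on balls whose closures lie in $\{f>0\}$. It shows that each $g_l$ extends smoothly to $\{f>0\}$, where the bounds persist by continuity.
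\end{proof}

\subsection{Proof of the main results in Section \ref{sec:lip}}\label{sec:proof2}

In the next three lemmas, $f\neq0$ is admissible and $I$-flat for some $I\subseteq[n]$, and $R,\rho$ are given by \eqref{rho}. The fourth derivatives of $f$ are generically bounded. By Lemma \ref{rules}(iii), we may regard $f$ as a nonnegative $C^{3,1}$ function on $\bR^n$. Taylor's formula is thus available between any two points, with a uniform remainder. Moreover, generic inequalities between continuous functions, such as the flatness inequalities, hold everywhere.

The first lemma consists of inequalities of the kind used in \cite{FP,Glaeser}.

\begin{lemma}\label{basic}
\begin{enumerate}[label=(\roman*)]
\item $f\in S(\rho^4,\rho)$, and $\rho$ is a scale with $m=4$.
\item $-v^T(\nabla^2f)v\lesssim\sqrt f$, uniformly over unit vectors $v$.
\item $\|\nabla f\|\lesssim\rho\sqrt f$.
\item $\|\nabla\partial_if\|\lesssim\rho f^{1/4}$ for $i\in I$.
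\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_k(v)$ be the term of degree $k$ in the Taylor expansion of $f$ at $x$. From $f(x\pm v)\ge0$ we get
\begin{equation}\label{odd}
|T_1(v)+T_3(v)|\le f(x)+T_2(v)+C\|v\|^4 .
\end{equation}

(i) For $\|v\|\le\rho$, the right side of \eqref{odd} is $O(\rho^4)$. Equivalence of norms on cubic polynomials gives $|\partial^\alpha f|\lesssim\rho^{4-|\alpha|}$ for $|\alpha|=1,3$. For $|\alpha|=0,2$ this bound follows from \eqref{rho}. If $\sigma$ is the weight in Definition \ref{def:adm}, then $\rho\lesssim\sigma$, so for $|\alpha|\ge4$ we have $|\partial^\alpha f|\lesssim\sigma^{4-|\alpha|}\lesssim\rho^{4-|\alpha|}$. Hence $f\in S(\rho^4,\rho)$. By \eqref{rho}, also $R\in S(\rho^4,\rho)$, so $\rho$ is $\rho$-moderate.

(ii) The right side of \eqref{odd} is nonnegative. Take $\|v\|=f(x)^{1/4}$ there.

(iii) Let $\ell=\sqrt f/\rho$, so that $\ell\le\rho$ and $\rho^2\ell^2=f$. For a unit vector $v$, part (i) gives
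\[
0\le f(x+\ell v)=f(x)+\ell\langle\nabla f(x),v\rangle+O(f(x)).
\]
Hence $\ell\|\nabla f\|\lesssim f$, which is (iii). It also follows that $f(x+\ell v)\lesssim f(x)$.

(iv) With the same $\ell$ and $v$,
\[
\partial_if(x+\ell v)-\partial_if(x)=\ell\langle\nabla\partial_if(x),v\rangle+O(\rho\ell^2).
\]
By flatness and the last sentence of (iii), the left side is $O(f(x)^{3/4})$. Therefore
\[
\|\nabla\partial_if\|\lesssim f^{3/4}/\ell+\rho\ell=\rho f^{1/4}+\sqrt f\le2\rho f^{1/4}.\qedhere
\]
\end{proof}

We next construct the function $\gamma$ used in Algorithm \ref{alg}.

\begin{lemma}\label{gamma}
There is a generically nonnegative rational function $\gamma\in S(\rho^2,\rho)$ such that
\begin{equation}\label{cover}
\frac fR+\sum_{j\in[n]\setminus I}\frac{\gamma\,|\partial_j^2f|}{R}\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{jets} with $r=f$, $\sigma=\rho$, $\mu=R$ and $m=4$. If $|\alpha|=|\beta|+1$, then
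\[
\rho\,P_{i,\alpha}Q_\beta^3=\frac{R^{|\beta|}\,\partial^\alpha p_i\,(\partial^\beta q)^3}{\alpha!\,(\beta!)^3\,\nu^4}
\]
is a rational function in $S(\rho,\rho)$. Let $\gamma$ be the sum of the squares of these functions, that is,
\begin{equation}\label{gammadef}
\gamma=\rho^2\sum_i\ \sum_{|\alpha|=|\beta|+1}P_{i,\alpha}^2\,Q_\beta^6 .
\end{equation}

Fix a nonempty Zariski open set on which the estimates of Lemmas \ref{jets} and \ref{basic} hold. Suppose that the left side of \eqref{cover} tends to $0$ along a sequence in this set. By a diagonal argument, we may assume that all $P_{i,\alpha}$, $Q_\alpha$ and $J_\alpha$ converge along the sequence. Denote the limiting real series by $\bar P_i$, $\bar Q$ and $\bar J$. They satisfy \eqref{key}.

Since $f/R\to0$, the constant term of $\bar J$ vanishes. Its linear term vanishes by Lemma \ref{basic}(iii). Its quadratic term is $\frac12v^TGv$, where $G=\lim\rho^{-2}\nabla^2f$. We have $\|G\|=1$ by \eqref{rho}. The matrix $G$ is positive semidefinite by Lemma \ref{basic}(ii), and its rows with index in $I$ vanish by Lemma \ref{basic}(iv). If $I=[n]$, this is already a contradiction. Otherwise $G_{jj}>0$ for some $j\notin I$, and the choice of the sequence forces $\gamma/\rho^2\to0$.

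On the other hand, $\bar Q\neq0$. Let $k$ be its order. Since $\bar J$ has order $2$, the polynomial $\sum_i\bar P_i^2=\bar J\bar Q^2$ has order $2k+2$. The $\bar P_i$ have real coefficients, so the least of their orders is $k+1$. By \eqref{gammadef}, $\gamma/\rho^2$ then has a positive limit. This contradiction proves \eqref{cover}.
\end{proof}

The third lemma fixes the two penalty parameters. In it and in the proof of Theorem \ref{step}, we drop the subscript of $\delta_j,\tau_j,F_j,V_j,D_j,W_j,E_j,\omega_j$ whenever $j\in\cJ$ is fixed, and we put $d=|\delta_j|$.

\begin{lemma}\label{penalty}
One can choose $K$, and then $\Lambda$, so that for every $j\in\cJ$ the following hold generically:
\begin{enumerate}[label=(\roman*)]
\item $F\ge0$;
\item $|\partial_iF|\lesssim d^{-3}F^{3/4}$ for all $i\in I\cup\{j\}$;
\item $W\ge|b|/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{basic} and \ref{gamma}, $|a|\lesssim\rho^3$, $|b|\lesssim\rho^2$, $|c|\lesssim\rho$ and $\gamma\lesssim\rho^2$. Since $d=\gamma|b|/\rho^4$, it follows that
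\begin{equation}\label{sizes}
d\lesssim1,\qquad |b|\gtrsim d\rho^2,\qquad\gamma\gtrsim d\rho^2,\qquad|\tau|\lesssim\rho/d .
\end{equation}
Put $y=x+\tau(x)e_j$. Functions written without an argument are evaluated at $x$.

(i) Choose $K>1$ so that the remainder of the cubic Taylor expansion of $f$ over any step of length $t$ is at most $(K-1)t^4$ in absolute value. Then \eqref{tauF} gives $F\ge f(y)+\tau^4\geq0$. In particular,
\begin{equation}\label{Fbig}
f(y)\le F,\qquad|\tau|\le F^{1/4}.
\end{equation}

(ii) Differentiating \eqref{tauF} and using $a+b\tau=0$, we obtain
\begin{equation}\label{dF}
\partial_iF=\Big(\partial_if+\tau\,\partial_ia+\frac{\tau^2}2\partial_ib+\frac{\tau^3}6\partial_ic\Big)+Z\,\partial_i\tau,
\qquad \partial_i\tau=-\frac{\partial_ia+\tau\,\partial_ib}{b},
\end{equation}
where $Z=c\tau^2/2+4K\tau^3$. By \eqref{sizes}, $|Z|\lesssim\rho\tau^2/d$.

For $i=j$, the bracket in \eqref{dF} equals $c\tau^2/2+\tau^3\partial_jc/6$, and $\partial_j\tau=-1-\tau c/b$. The terms $c\tau^2/2$ cancel, so
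\[
|\partial_jF|=\Big|\frac{\tau^3}{6}\partial_jc-4K\tau^3-\frac{Z\tau c}{b}\Big|\lesssim d^{-2}|\tau|^3\lesssim d^{-3}F^{3/4}.
\]

Now let $i\in I$. By Taylor's formula, the bracket in \eqref{dF} equals $\partial_if(y)+O(|\tau|^3)$. This is $O(F^{3/4})$ by flatness at $y$ and \eqref{Fbig}. Taylor's formula and Lemma \ref{basic}(i) also give $\rho(y)\lesssim\rho+|\tau|\lesssim\rho/d$. Using Lemma \ref{basic}(iv) at $y$, we get
\[
|\partial_ia+\tau\,\partial_ib|\lesssim|\partial_j\partial_if(y)|+\tau^2\lesssim\rho(y)f(y)^{1/4}+\tau^2\lesssim\frac\rho d\,F^{1/4}.
\]
Hence $|\partial_i\tau|\lesssim F^{1/4}/(d^2\rho)$, and $|Z\,\partial_i\tau|\lesssim d^{-3}\tau^2F^{1/4}\le d^{-3}F^{3/4}$. This proves (ii).

(iii) Since $Df\ge0$, only the points where $V<|b|/4$ need attention. We claim that $f\gtrsim d^4\rho^4$ at these points.

If $b<0$, Lemma \ref{basic}(ii) gives $f\gtrsim b^2\gtrsim d^2\rho^4\gtrsim d^4\rho^4$. If $b>0$, then $V<b/4$ implies
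\[
|c\tau|/6+K\tau^2>b/4\gtrsim d\rho^2 .
\]
As $|c|\lesssim\rho$ and $d\lesssim1$, this forces $|\tau|\gtrsim d\rho$. Then $|a|=|b\tau|\gtrsim d^2\rho^3$, and Lemma \ref{basic}(iii) gives $f\gtrsim a^2/\rho^2\gtrsim d^4\rho^4$. The claim follows.

At these points we therefore have
\[
Df=\frac{\Lambda f}{\gamma d^6}\gtrsim\Lambda d^{-2}\rho^2,\qquad\text{whereas}\qquad |V|+|b|\lesssim d^{-2}\rho^2 .
\]
The implied constants do not depend on $\Lambda$. So $W=V+Df\ge|b|/4$ once $\Lambda$ is large enough, and one value of $\Lambda$ serves all $j\in\cJ$.
\end{proof}

It remains to choose $M$ so as to absorb the negative powers of $d$.

\begin{proof}[\textbf{Proof of Theorem \ref{step}}]
Take $K$ and $\Lambda$ from Lemma \ref{penalty}, and fix $j\in\cJ$. Say that a function $h$ has \emph{type} $k$ if $h\in S(d^{-N}\rho^k,d^N\rho)$ for some integer $N\ge0$. Since $d\lesssim1$, this inclusion persists when $N$ is increased. Sums preserve the type, and products add types.

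Suppose that $h$ satisfies this inclusion and that $|h|\gtrsim d^L\rho^k$ for some integer $L\geq0$. Then for $|\alpha|\ge1$,
\[
|\partial^\alpha h|\lesssim|h|\,d^{-N-L}(d^N\rho)^{-|\alpha|}\lesssim|h|\,(d^{2N+L}\rho)^{-|\alpha|}.
\]
So $h$ is $(d^{2N+L}\rho)$-moderate, and $1/h$ has type $-k$.

By \eqref{sizes}, this observation applies to $b$, $\gamma$ and $\delta$, which have types $2$, $2$ and $0$. It follows that $\tau$, $D$, $E$, $W$ and $F$ have types $1$, $-2$, $0$, $2$ and $4$. The observation then applies to $E$ and $W$ as well, because $E\ge1$ and, by Lemma \ref{penalty}(iii), $W\gtrsim d\rho^2$. Hence there is an integer $N\ge3$, common to all $j\in\cJ$, such that with $\sigma=d^N\rho$,
\begin{equation}\label{types}
\begin{gathered}
\tau\in S(d^{-N}\rho,\sigma),\qquad F\in S(d^{-N}\rho^4,\sigma),\qquad W\lesssim d^{-N}\rho^2,\\
\text{and $\delta$, $E$, $W$, $\rho$ are $\sigma$-moderate.}
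\end{gathered}
\end{equation}
In particular, $\sigma$ is $\sigma$-moderate. Since $\sigma^4=\delta^{4N}R$ is rational, $\sigma$ is a scale.

None of the functions in \eqref{types} depends on $M$. We now put $M=8N$, taking $N=3$ if $\cJ$ is empty. We have $\Theta\in S(1,\rho)$, and $\Theta\gtrsim1$ by \eqref{cover}. Thus $\Theta^{-1}\in S(1,\rho)$ and $\Theta^{-1}\gtrsim1$.

(i) The function $f_0=\delta_0^{M+1}R/\Theta$ is rational, nonnegative and in $S(\rho^4,\rho)$, so it is admissible. Since $0\le\delta_0\le1$ and $M\ge3(M+1)/4$,
\[
\|\nabla f_0\|\lesssim\delta_0^M\rho^3\le\delta_0^{3(M+1)/4}\rho^3\lesssim f_0^{3/4}.
\]

(ii) The function $\omega=\delta^M/(\Theta E)$ is generically positive and $\sigma$-moderate, and $\omega\lesssim d^{8N}$. By \eqref{types},
\[
\omega F\in S(d^{7N}\rho^4,\sigma)\subseteq S(\sigma^4,\sigma).
\]
Together with Lemma \ref{penalty}(i), this shows that $\omega F$ is admissible. By \eqref{types} we also have $F^{1/4}/\sigma\lesssim d^{-5N/4}$. For $i\in I\cup\{j\}$, Lemma \ref{penalty}(ii) therefore gives
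\[
|\partial_i(\omega F)|\lesssim\omega\big(|\partial_iF|+F/\sigma\big)\lesssim\omega\,d^{-2N}F^{3/4}\lesssim(\omega F)^{3/4},
\]
where the last step uses $\omega^{1/4}\lesssim d^{2N}$.

(iii) The rational function $\omega W$ is generically positive and $\sigma$-moderate, and $\omega W\lesssim d^{7N}\rho^2$. By Theorem \ref{tame}, $\omega W=\sum_lg_l^2$ with rational $g_l\in S(d^{7N/2}\rho,\sigma)$. Then $\tau^2\omega W=\sum_l(\tau g_l)^2$, and
\[
\tau g_l\in S(d^{5N/2}\rho^2,\sigma)\subseteq S(\sigma^2,\sigma).
\]
Functions in $S(\sigma^2,\sigma)$ have generically bounded second derivatives, which proves (iii).
\end{proof}

The main theorem now follows by induction.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
(i) We show that every admissible $I$-flat function $f$ is a finite sum of squares of rational functions with generically bounded second derivatives. We use induction on $n-|I|$, and we may assume $f\ne0$.

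If $I=[n]$, then \eqref{cover} reads $f\gtrsim R$. By Lemma \ref{basic}(i), $\rho$ is a scale and $f$ is $\rho$-moderate. Theorem \ref{tame} writes $f$ as a sum of squares of rational functions in $S(\sqrt f,\rho)\subseteq S(\rho^2,\rho)$. Their second derivatives are generically bounded.

If $I\ne[n]$, we use \eqref{decomp} with the parameters of Theorem \ref{step}. The induction hypothesis applies to $f_0$ and to each $\omega_jF_j$. The remaining terms are covered by Theorem \ref{step}(iii). This completes the induction.

Every admissible function is $\emptyset$-flat. Statement (i) thus follows from Lemma \ref{rules}(iii) with $k=1$ and $\Omega=\bR^n$.

(ii) Let $f\neq0$ be a nonnegative polynomial of degree $k$, and put $w=(1+\|x\|^2)^k$. The function $f/w^2$ and each of its derivatives are bounded on $\bR^n$. So $f/w^2$ is admissible, with $\sigma=1$. By (i), $f/w^2=\sum_lg_l^2$ for rational functions $g_l$ with $C^{1,1}$ extensions to $\bR^n$. Then $f=\sum_l(wg_l)^2$, and each $wg_l$ extends to a $C^1$ function with locally Lipschitz gradient.
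\end{proof}

\section{Concluding remarks}\label{sec:conclude}

The best differentiability class in Hilbert's 17th problem is $C^\infty$ for $n\le2$ by \cite{Scheiderer}. For $n\geq4$ it is locally $C^{1,1}$, by Theorem \ref{main} and Subsection \ref{sharp}. For $n=3$ our theorem gives locally $C^{1,1}$ summands, and we have not determined whether $C^2$ summands always exist. Our proof also gives no explicit bound on the degrees or on the number of the summands. It is natural to ask whether their number can be bounded in terms of $n$ alone, as in Pfister's theorem \cite{Pfister}.

\appendix
\section{Algebraic results used in the proofs}\label{app}

All rings below are commutative with unit. The first result is due to Artin \cite{Artin}. The version for rational functions follows from the one for polynomials on multiplying by the square of a denominator.

\begin{thm}\label{artin}
If $r\in\bR(x_1,\dots,x_n)$ is generically nonnegative, then $rq^2=\sum_ip_i^2$ for a nonzero real polynomial $q$ and finitely many real polynomials $p_i$.
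\end{thm}

The second is the abstract Positivstellensatz \cite{Krivine,Stengle}; see \cite[Section 4.4]{BCR}.

\begin{thm}\label{pss}
Let $A$ be a ring containing $\mathbb Q$, and let $u\in A$. Suppose that $\varphi(u)>0$ for every ring homomorphism $\varphi$ from $A$ to a real closed field. Then $tu=1+s$ for some sums of squares $s,t$ of elements of $A$.
\end{thm}

The third is the extension theorem for integral extensions; see \cite[Chapter VII, \S3]{Lang}.

\begin{thm}\label{extend}
If a ring $B$ is integral over a subring $A$, then every homomorphism from $A$ to an algebraically closed field extends to $B$.
\end{thm}

\end{document}
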